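\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\let\eps=\varepsilon
\let\phi=\varphi
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cW{\mathcal W}

\begin{document}
\title{Bounded degree spanning subgraphs of pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k\ge2$ there is an $\eps>0$ such that every $n$-vertex $(p,\beta)$-bijumbled graph $G$ with $p>0$ and
\[\beta\le\eps p^{k-1}\delta(G)\]
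contains every $n$-vertex graph of maximum degree at most $k$. This extends Morris's theorem on $K_{k+1}$-factors and proves his conjecture that $\beta\le\eps p^kn$ suffices when $\delta(G)=\Omega(pn)$. For $k\geq3$ the best previous condition was $\beta\le\eps p^{(3k+1)/2}n$.

For $k\le4$ we show that our condition is tight up to the value of $\eps$, throughout the range of minimum degrees. We also show that the known condition $\beta\le\eps p^{5/2}n$ for the square of a Hamilton cycle is tight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

An $n$-vertex graph is \emph{$k$-universal} if it contains every graph with at most $n$ vertices and maximum degree at most $k$. When $k+1$ divides $n$, one of these graphs is the \emph{$K_{k+1}$-factor}, the disjoint union of $n/(k+1)$ copies of $K_{k+1}$. In several settings, the conditions which force a $K_{k+1}$-factor are expected to force $k$-universality as well. For minimum degree conditions this is the conjecture of Bollob\'as, Eldridge and Catlin, and for random graphs we refer to the recent work of Campos, Morris, Morris and Riordan~\cite{CMMR}. Here we consider the question for pseudorandom graphs.

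\begin{dfn}
Let $p\in[0,1]$. A graph $G$ is \emph{$(p,\beta)$-bijumbled} if all $A,B\subseteq V(G)$ satisfy
\begin{equation}\label{eq:bij}
\big|e(A,B)-p|A||B|\big|\le\beta\sqrt{|A||B|},
\end{equation}
where $e(A,B)$ counts the pairs $(a,b)\in A\times B$ with $ab\in E(G)$.
\end{dfn}

The main examples are \emph{$(n,d,\lambda)$-graphs}, the $d$-regular graphs on $n$ vertices in which every adjacency eigenvalue other than the first has absolute value at most $\lambda$. These are $(d/n,\lambda)$-bijumbled by the expander mixing lemma. See~\cite{KS06} for background.

Krivelevich, Sudakov and Szab\'o~\cite{KSS04} conjectured that $\lambda\le\eps d^2/n$ forces a triangle factor when $3\mid n$. After progress by Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP17}, by Han, Kohayakawa, Morris and Person~\cite{HKMP19} and by Nenadov~\cite{Nen}, their conjecture was proved by Morris in the following general form.

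\begin{thm}[{\cite[Theorem 1.4]{Mor}}]\label{thm:morris}
Given $k\ge2$ and $c>0$, there is an $\eps>0$ for which the following holds. If $G$ is $(p,\beta)$-bijumbled on $n$ vertices, where $p>0$, $(k+1)\mid n$, $\delta(G)\ge cpn$ and $\beta\le\eps p^kn$, then $G$ has a $K_{k+1}$-factor.
\end{thm}

He conjectured that the same hypothesis gives much more.

\begin{conj}[{\cite[Conjecture 9.1]{Mor}}]\label{conj}
Given $k\ge2$ and $c>0$, there is an $\eps>0$ such that the conditions $p>0$, $\delta(G)\ge cpn$ and $\beta\le\eps p^kn$ make an $n$-vertex $(p,\beta)$-bijumbled graph $G$ $k$-universal.
\end{conj}

The case $k=2$ follows from Theorem~\ref{thm:morris} and the work of Han, Kohayakawa, Morris and Person~\cite{HKMP21}, see~\cite[Corollary 1.5]{Mor}. For $k\ge3$, the strongest earlier result that we know of is a consequence of the sparse blow-up lemma of Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP16}. It requires $\beta\le\eps p^{(3k+1)/2}n$ and $\delta(G)\ge pn/2$. We prove the conjecture for every $k$, in a form which needs no separate assumption on the minimum degree.

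\begin{thm}\label{thm:main}
For every $k\ge2$ there is an $\eps>0$ such that every $(p,\beta)$-bijumbled graph $G$ with $p>0$ and $\beta\le\eps p^{k-1}\delta(G)$ is $k$-universal.
\end{thm}

Conjecture~\ref{conj} follows, with $c\eps$ in the role of $\eps$. Theorem~\ref{thm:main} also applies when $\delta(G)=o(pn)$, a range which Theorem~\ref{thm:morris} does not cover even for triangle factors. For regular graphs we obtain the following.

\begin{cor}
For every $k\ge2$ there is an $\eps>0$ such that every $(n,d,\lambda)$-graph with $d>0$ and $\lambda\le\eps d^k/n^{k-1}$ is $k$-universal.
\end{cor}

In particular, graphs with $\lambda=O(\sqrt d)$ are $k$-universal once $d\ge Cn^{1-1/(2k-1)}$, whereas the result of~\cite{ABHKP16} needs $d\ge Cn^{1-1/(3k)}$.

\medskip

When $\delta(G)=\Theta(pn)$, the exponent in Theorem~\ref{thm:main} is optimal for $k=2$ by the triangle-free graphs of Alon~\cite{Alon}. It is optimal for $k=3$ by the recent $K_4$-free graphs of Han, Ihringer and Van Maldeghem~\cite{HIV}. Placing these graphs inside a single neighbourhood gives one further value of $k$, and gives all minimum degrees.

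\begin{prop}\label{prop:tight}
Let $k\in\{2,3,4\}$. There is a constant $C$ such that the following holds for arbitrarily small values of $p>0$. For all positive integers $n,D$ with $p^{1-k}\sqrt{pn}\le D\le pn/2$, there is an $n$-vertex $(p,Cp^{k-1}D)$-bijumbled graph with minimum degree at least $D$ and with a vertex that lies in no copy of $K_{k+1}$.
\end{prop}

The lower bound on $D$ loses nothing. Indeed, for $p\le1/2$, the hypothesis of Theorem~\ref{thm:main} itself forces $\delta(G)\ge p^{1-k}\sqrt{pn}$ (see the proof of Fact~\ref{fact}). For $k\ge5$ we do not know whether the theorem is tight.

One might also hope to strengthen Theorem~\ref{thm:morris} by replacing the $K_{k+1}$-factor with the $k$th power of a Hamilton cycle. This turns out to be impossible, at least for $k\le3$.

\begin{prop}\label{prop:power}
Let $k\in\{2,3\}$. There is a constant $C$ such that, for arbitrarily small values of $p>0$ and infinitely many $n$ for each of them, there is an $n$-vertex $(p,Cp^{k+1/2}n)$-bijumbled graph with minimum degree at least $pn/2$ which does not contain the $k$th power of a Hamilton path.
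\end{prop}

It was shown in~\cite{ABHKP17} that $\beta\le\eps p^{5/2}n$ and $\delta(G)\ge pn/2$ force the square of a Hamilton cycle, so that result is tight. Since the square of a path is $2$-degenerate, we also see that maximum degree cannot be replaced by degeneracy in Theorem~\ref{thm:main}, even for graphs of bounded degree.

Our proof of Theorem~\ref{thm:main} does not use Theorem~\ref{thm:morris}, and so it also gives a short new proof of that theorem.

\section{Proof of main theorem}\label{sec:main}

In this section we describe the argument and deduce Theorem~\ref{thm:main} from one proposition and two lemmas, which are proved afterwards. For $S,W\subseteq V(G)$, we write $N_W(S)$ for the set of common neighbours of $S$ in $W$, with $N_W(\emptyset)=W$, and we put $\deg_W(S)=|N_W(S)|$.

Let $F$ be the graph to be embedded. The outer framework comes from the blow-up lemma of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS97} and its sparse version~\cite{ABHKP16}. We set aside an independent set $X\subseteq V(F)$, embed $F-X$ by a random greedy algorithm, and embed $X$ by a perfect matching.

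The difficulty is that the condition $\beta\le\eps p^kn$ leaves no power of $p$ to spare. A single greedy step can be atypical with a probability which is small but constant. Moreover, we cannot ensure that a given vertex of $G$ is a candidate for any vertex of $X$. We therefore allow a small linear number of failures and repair them. The repair is possible because the probability of $\eta n$ failures is far below $2^{-n}$ when $\eps\ll\eta$. This lets us control \emph{all} large subsets of $V(G)$ at once, including those which are only determined later in the proof.

\begin{prop}\label{prop:random}
For all $k\ge2$ and $0<\gamma<1$ there is an $\eta_0>0$ such that for each $0<\eta\le\eta_0$ there is an $\eps>0$ with the following property. Let $G$ be an $n$-vertex $(p,\beta)$-bijumbled graph with $n\ge1/\eps$, $p^kn\ge n^{1/3}$ and $\beta\le\eps p^kn$, and let $R\subseteq V(G)$ have size at most $\gamma n/4$. Let $F$ be an $n$-vertex graph with $\Delta(F)\le k$. Let $X,B\subseteq V(F)$ be disjoint sets such that $|X|\ge\gamma n$ and no vertex of $X$ has a neighbour in $X\cup B$. For $x\in X\cup B$, put $J_x=N_F(x)\setminus B$.

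Then there is an embedding $\phi$ of $F-X$ in $G-R$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{P:a} For every $W\subseteq V(G)$ with $|W|\ge\eta n$, all but at most $\eta n$ vertices $x\in X\cup B$ satisfy $\deg_W(\phi(J_x))\ge p^{|J_x|}|W|/2$.
\item\label{P:b} For every $X_0\subseteq X$ with $|X_0|\le\eta n$, the map $\phi$ extends to an embedding of $F-(X\setminus X_0)$ in $G-R$.
\end{enumerate}
\end{prop}

Property~\ref{P:a} implies that any large subset of $X$ has a candidate in any large subset of $V(G)$. By the next lemma, this suffices for the final matching once a few vertices have been removed from each side.

\begin{lem}\label{lem:match}
Let $m>0$ and let $\cA$ be a bipartite graph with classes $X$ and $V$. Suppose that there is an edge between any $S\subseteq X$ and $W\subseteq V$ with $|S|,|W|>m$. Let $A\subseteq V$ and suppose that $|A|,|X|>4m$. Then there are $X_0\subseteq X$ and $Z\subseteq V$, each of size at most $m$, such that $\cA[X\setminus X_0,L]$ has a perfect matching whenever
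\[A\setminus Z\subseteq L\subseteq V\setminus Z\qquad\text{and}\qquad|L|=|X\setminus X_0|.\]
\end{lem}

Property~\ref{P:b} deals with $X_0$. To cover a vertex $v\in Z$, we re-embed a ball of radius two in $F$ so that its centre goes to $v$. With radius two, the vertices constrained by $v$ are distinct from those constrained by the rest of the embedding. Hence no vertex of the ball has more than $k$ constraints in total, and the following lemma applies.

\begin{lem}\label{lem:greedy}
Let $G$ be $(p,\beta)$-bijumbled with $p>0$, and let $H$ be a graph with at most $h$ vertices and $\Delta(H)\le k$. Suppose that sets $U_y\subseteq V(G)$, $y\in V(H)$, satisfy
\[p^{\deg_H(y)}|U_y|\ge2^{k+2}(k+h)\max\{\beta,1\}.\]
Then there is an embedding $\psi$ of $H$ in $G$ with $\psi(y)\in U_y$ for all $y$.
\end{lem}

We cover $Z$ in two stages, using a random reserve for the few vertices missed by the first stage. Similar devices appear in~\cite{HKMP21,Mor}, and covering bad vertices by well separated pieces of the target graph is also a step in~\cite{CMMR}. Besides the three statements above, we need only Chernoff's inequality and two simple consequences of~\eqref{eq:bij}, Fact~\ref{fact} and Lemma~\ref{lem:deg}.

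\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix
\[\gamma=\frac1{3k^6},\qquad\rho=\frac\gamma{40},\qquad\eta=\min\Big\{\eta_0,\frac\rho{4k^2}\Big\},\]
where $\eta_0$ is given by Proposition~\ref{prop:random}, and let $\eps$ be sufficiently small in terms of these constants. Let $G$ be as in the theorem, with $n$ vertices, and write $\delta=\delta(G)$. By Fact~\ref{fact}, $n$ is as large as we wish and
\begin{equation}\label{eq:basic}
\delta\le2pn,\qquad\beta\le2\eps p^kn,\qquad p^kn\ge n^{1/3},\qquad p^{k-1}\delta\ge n^{1/3}.
\end{equation}
Let $\Delta(F)\le k$. Adding isolated vertices, we may assume that $F$ has exactly $n$ vertices.

\medskip\noindent\emph{Preparation.}
A ball of radius five in $F$ has at most $k^6$ vertices, so we can greedily find $3\gamma n$ vertices at pairwise distance at least six. Split them into sets $X$ and $P$, each of size at least $\gamma n$. For $z\in P$, let $B_z$ be the ball of radius two around $z$, and let $B=\bigcup_{z\in P}B_z$. Then $|B_z|\le k^2+1$, and the balls are disjoint with no edges between them. Also, $B$ contains no vertex of $X$ and no neighbour of one. Define $J_x$ as in Proposition~\ref{prop:random}. Thus $J_x=N_F(x)$ for $x\in X$, and $J_y=N_F(y)\setminus B_z$ for $y\in B_z$.

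Put each vertex of $G$ into a set $Q_2$ independently with probability $2\rho$. Since $\delta\ge n^{1/3}$, Chernoff's inequality shows that there is an outcome with
\begin{equation}\label{eq:Q2}
\rho n\le|Q_2|\le3\rho n\qquad\text{and}\qquad\deg_{Q_2}(v)\ge\rho\delta\quad\text{for all }v\in V(G).
\end{equation}
Choose disjoint sets $A,Q_1\subseteq V(G)\setminus Q_2$ of size $\lceil\rho n\rceil$. Then $R=A\cup Q_1\cup Q_2$ has at most $\gamma n/4$ vertices.

\medskip\noindent\emph{Phase 1: the random embedding.}
Let $\phi$ be given by Proposition~\ref{prop:random}. Define a bipartite graph $\cA$ between $X$ and $V(G)$ by joining $x$ to every common neighbour of $\phi(N_F(x))$. By~\ref{P:a}, we may apply Lemma~\ref{lem:match} to $\cA$ and $A$ with $m=\eta n$. We obtain $X_0\subseteq X$ and $Z\subseteq V(G)$, each of size at most $\eta n$. Using~\ref{P:b}, extend $\phi$ to $X_0$, still avoiding $R$. Let $Z_1$ be the set of vertices of $Z$ outside the image of $\phi$.

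\medskip\noindent\emph{Phase 2: covering $Z$.}
Let $v\in Z_1$ and $z\in P$. A \emph{patch} with \emph{target} $v$ and \emph{centre} $z$ is an embedding $\psi$ of $F[B_z]$ in $G$ such that
\begin{itemize}
\item $\psi(z)=v$;
\item $\psi(y)$ is adjacent to every vertex of $\phi(J_y)$, for each $y\in B_z$;
\item the \emph{fresh vertices} $\psi(B_z\setminus\{z\})$ lie in $Q_1\cup Q_2$.
\end{itemize}
A patch has at most $k^2$ fresh vertices.

\begin{clm}\label{clm:patch}
Let $P'\subseteq P$ and $Q\subseteq Q_1\cup Q_2$ satisfy $|P'|>\eta n$ and $|Q|\ge\rho n/2$. Let $v\in Z_1\setminus Q$ satisfy $\deg_Q(v)\ge\rho\delta/8$. Then there is a patch with target $v$, centre in $P'$ and fresh vertices in $Q$.
\end{clm}

To prove the claim, apply~\ref{P:a} with $W=Q$. As the balls are disjoint, some $z\in P'$ has $\deg_Q(\phi(J_y))\ge p^{|J_y|}|Q|/2$ for all $y\in B_z$. Let $H=F[B_z]-z$. If $y$ is a neighbour of $z$, then $J_y=\emptyset$ and $\deg_H(y)\le k-1$, and we put $U_y=N_Q(v)$. For any other $y\in V(H)$ we have $\deg_H(y)+|J_y|\le k$, and we put $U_y=N_Q(\phi(J_y))$. By~\eqref{eq:basic}, in both cases
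\[p^{\deg_H(y)}|U_y|\ge\min\Big\{\frac{\rho p^{k-1}\delta}8,\frac{\rho p^kn}4\Big\}=\frac{\rho p^{k-1}\delta}8\ge\frac\rho8\max\Big\{\frac\beta\eps,n^{1/3}\Big\}.\]
Lemma~\ref{lem:greedy} now embeds $H$, and mapping $z$ to $v$ completes the patch. This proves the claim.

\medskip

We choose at most one patch for each target in $Z_1$, with distinct centres, and we use only centres $z$ with $\phi(B_z)\cap Z=\emptyset$. At least $\gamma n-2\eta n>\eta n$ centres are therefore available at all times.

In the first stage, take a maximal family of such patches whose sets of fresh vertices are pairwise disjoint and lie in $Q_1\setminus Z$. Let $Z_2\subseteq Z_1$ consist of the vertices which are not targets of these patches, and let $Q$ be the unused part of $Q_1\setminus Z$. Then $|Q|\ge\rho n-(k^2+1)\eta n\ge\rho n/2$. By maximality and Claim~\ref{clm:patch}, every $v\in Z_2$ has $\deg_Q(v)<\rho\delta/8\le p|Q|/2$. Lemma~\ref{lem:deg} gives
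\[|Z_2|\le\frac{8\beta^2}{p^2|Q|}\le\frac{16\eps^2p^{2k-4}\delta^2}{\rho n}\le\frac{16\eps^2\delta}{\rho}\le\frac{\rho\delta}{2(k^2+1)}.\]

In the second stage, choose patches for the vertices of $Z_2$ one at a time, with pairwise disjoint sets of fresh vertices in $Q_2\setminus Z_2$. At each step at most $(k^2+1)|Z_2|\le\rho\delta/2$ vertices of $Q_2$ are unavailable. So by~\eqref{eq:Q2}, Claim~\ref{clm:patch} always provides the next patch.

Now discard every first-stage patch whose target is a fresh vertex of a second-stage patch. The images of the remaining patches are pairwise disjoint, avoid the image of $\phi$, and together contain $Z_1$. For each remaining patch $\psi$, with centre $z$, replace $\phi$ by $\psi$ on $B_z$. Since there are no edges between distinct balls, the result $\phi'$ is an embedding of $F-(X\setminus X_0)$. No vertex of $Z$ was released, so the image of $\phi'$ contains $Z$. This image also avoids $A\setminus Z$.

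\medskip\noindent\emph{Phase 3: the matching.}
Let $L$ be the set of vertices outside the image of $\phi'$. Then $A\setminus Z\subseteq L\subseteq V(G)\setminus Z$ and $|L|=|X\setminus X_0|$, so $\cA[X\setminus X_0,L]$ has a perfect matching. The set $X$ is independent, and $\phi'$ agrees with $\phi$ on its neighbours. Hence this matching extends $\phi'$ to an embedding of $F$.
\end{proof}

Section~\ref{sec:prelim} collects basic tools and proves Lemma~\ref{lem:greedy}. Section~\ref{sec:count} contains the counting estimate behind Proposition~\ref{prop:random}, which is proved in Section~\ref{sec:random}. We prove Lemma~\ref{lem:match} in Section~\ref{sec:match}, and Propositions~\ref{prop:tight} and~\ref{prop:power} in Section~\ref{sec:constr}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
An \emph{embedding} is an injective homomorphism. We write $v(H)$ and $e(H)$ for the numbers of vertices and edges of $H$. We omit braces in $N_W(\{v\})$ and $\deg_W(\{v\})$, and we omit the subscript when $W=V(G)$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

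\subsection{Properties of bijumbled graphs}

\begin{fact}\label{fact}
For all $k\ge2$ and $n_0$ there is an $\eps>0$ such that every $n$-vertex $(p,\beta)$-bijumbled graph with $p>0$, minimum degree $\delta$ and $\beta\le\eps p^{k-1}\delta$ satisfies $n\ge n_0$ and~\eqref{eq:basic}.
\end{fact}

\begin{proof}
Taking $A=B=\{v\}$ in~\eqref{eq:bij} gives $p\le\beta\le\eps pn$, so $n\ge1/\eps$. Taking $A=B=V(G)$ shows that the average degree is within $\beta$ of $pn$. Hence $\delta\le pn+\eps\delta$, which gives $\delta\le2pn$ and $\beta\le2\eps p^kn$.

Suppose that $p\le1/2$. Some vertex $v$ has degree at least $pn-\beta\ge pn/2$, and~\eqref{eq:bij} applied to $\{v\}$ and $N(v)$ gives $\beta\ge\sqrt{pn/8}$. Together with $\beta\le2\eps p^kn$, this yields $p\ge n^{-1/(2k-1)}$. Thus $p^kn\ge n^{1/3}$ and $p^{k-1}\delta\ge\beta/\eps\ge\sqrt{pn}\ge n^{1/3}$.

If $p>1/2$, apply~\eqref{eq:bij} to a vertex of minimum degree and $V(G)$. This gives $\delta\ge n/2-\delta\sqrt n$, so $\delta\ge\sqrt n/4$. The last two bounds in~\eqref{eq:basic} follow because $n$ is large.
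\end{proof}

\begin{lem}\label{lem:deg}
Let $G$ be $(p,\beta)$-bijumbled with $p>0$, and let $\emptyset\ne W\subseteq V(G)$. Then at most $8\beta^2/(p^2|W|)$ vertices $v$ satisfy $\big|\deg_W(v)-p|W|\big|>p|W|/2$.
\end{lem}

\begin{proof}
Let $S$ be the set of these vertices for which the difference has a given sign. Then $p|S||W|/2\le\beta\sqrt{|S||W|}$ by~\eqref{eq:bij}, so $|S|\le4\beta^2/(p^2|W|)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
Put $\Lambda=4(k+h)\max\{\beta,1\}$. We embed the vertices one at a time. For an unembedded vertex $y$, let $r(y)$ be its number of unembedded neighbours. Let $C(y)$ be the set of vertices of $U_y$ adjacent to the images of all its embedded neighbours. We maintain the inequality $(p/2)^{r(y)}|C(y)|\ge\Lambda$, which holds at the start.

To embed $x$, we need an unused $v\in C(x)$ with $\deg_{C(y)}(v)\ge p|C(y)|/2$ for each unembedded neighbour $y$ of $x$. If such a neighbour $y$ exists, then $|C(x)|,|C(y)|\ge\Lambda/p$. So by Lemma~\ref{lem:deg}, the degree conditions exclude at most $8k\beta^2/(p\Lambda)\le|C(x)|/2$ vertices. In all cases at least $\Lambda/2>h$ vertices remain, and one of them is unused.
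\end{proof}

\subsection{Concentration of random variables}
Besides Chernoff's inequality for binomial variables, we use the following variant.

\begin{lem}\label{lem:chernoff}
Let $\xi_1,\dots,\xi_m$ be $\{0,1\}$-valued random variables with $\PP[\xi_j=1\mid\xi_1,\dots,\xi_{j-1}]\le q_j$, where the $q_j$ are constants with sum at most $\mu$. Then $\PP\big[\sum_j\xi_j\ge2\mu\big]\le e^{-\mu/3}$.
\end{lem}

\begin{proof}
The expectation of $2^{\sum_j\xi_j}$ is at most $\prod_j(1+q_j)\le e^\mu$. Now use Markov's inequality and $e/4\le e^{-1/3}$.
\end{proof}

\subsection{Thinning lists}
The next lemma turns expansion of a family of lists into a bound on their overlap.

\begin{lem}\label{lem:thin}
Let $\ell\ge8$ be an integer and let $L(x)\subseteq Y$, $x\in S$, be sets. Suppose that for every $W\subseteq Y$ with $|W|\le16|S|$, at most $|W|/16$ elements $x\in S$ have $|L(x)\setminus W|<\ell$. Then there are sets $L'(x)\subseteq L(x)$ of size $\ell$ such that each element of $Y$ lies in at most $\ell/8$ of them.
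\end{lem}

\begin{proof}
Form a network with arcs of capacity $\ell$ from a source to each $x\in S$, arcs of capacity $1$ from $x$ to each $v\in L(x)$, and arcs of capacity $\lfloor\ell/8\rfloor\ge\ell/16$ from each $v\in Y$ to a sink. Consider a cut whose source side consists of the source, $S'\subseteq S$ and $W\subseteq Y$. Its capacity is at least
\[\ell|S\setminus S'|+\sum_{x\in S'}|L(x)\setminus W|+\frac{\ell|W|}{16}.\]
If $|W|>16|S|$, then the last term is at least $\ell|S|$. Otherwise the first two terms sum to at least $\ell(|S|-|W|/16)$. So there is an integral flow of value $\ell|S|$, and it defines the sets $L'(x)$.
\end{proof}

\section{Counting atypical homomorphisms}\label{sec:count}

Throughout this section, $G$ is an $n$-vertex $(p,\beta)$-bijumbled graph with $p>0$ and $\beta\le\eps p^kn$, where $\eps\le1$. Let $V^*$ be the set of vertices of degree at most $2pn$. Lemma~\ref{lem:deg} gives
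\begin{equation}\label{eq:Vstar}
|V(G)\setminus V^*|\le8\eps^2n.
\end{equation}
Both proofs below remove one edge at a time and apply the Cauchy--Schwarz inequality, a standard method for bijumbled graphs (see for example~\cite{CFZ}).

\begin{lem}\label{lem:upper}
Let $H$ be a graph. For $y\in V(H)$, let $U_y\subseteq V(G)$ and let $u_y\ge|U_y|$ satisfy $p^{\deg_H(y)}u_y\ge p^kn$. Then at most $(2p)^{e(H)}\prod_yu_y$ homomorphisms $H\to G$ map each $y$ into $U_y$.
\end{lem}

\begin{proof}
Write $f(H')$ for the number of such homomorphisms of a subgraph $H'\subseteq H$, and let $T=(2p)^{e(H)}\prod_yu_y$. The hypothesis passes to subgraphs, and we use induction on $e(H)$, the case $e(H)=0$ being clear.

Let $yz\in E(H)$. For each homomorphism of $H-y-z$ counted by $f$, apply~\eqref{eq:bij} to the sets of possible images of $y$ and of $z$ in $H-yz$. Summing and using Cauchy--Schwarz, we get
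\[f(H)\le pf(H-yz)+\beta\sqrt{f(H-z)f(H-y)}.\]
By induction, $pf(H-yz)\le T/2$ and
\[f(H-z)\le\frac{T}{(2p)^{\deg_H(z)}u_z}\le\frac T{2p^kn}.\]
The same bound holds for $f(H-y)$. As $\beta\le p^kn$, we obtain $f(H)\le T$.
\end{proof}

The following estimate will be applied both to large and to very small sets $W$. For the latter, it is essential that the bound is proportional to $|W|$.

\begin{lem}\label{lem:atyp}
Let $H$ be a graph with $\Delta(H)\le k$, and let $J\subseteq V(H)$ consist of $a\le k$ vertices, each of degree at most $k-1$ in $H$. Let $W\subseteq V^*$ and $\tau>0$. Then the number of homomorphisms $\psi:H\to G$ with
\[\big|\deg_W(\psi(J))-p^a|W|\big|>\tau p^an\]
is at most
\[k^22^{e(H)+k+1}\cdot\frac{\eps^2}{\tau^2}\cdot\frac{|W|}n\cdot p^{e(H)}n^{v(H)}.\]
\end{lem}

\begin{proof}
Put $T=2^{e(H)+k}|W|p^{e(H)}n^{v(H)-1}$. Let $\cB$ be the set of these homomorphisms for which the difference has a given sign. It suffices to prove that $|\cB|\le(k\eps/\tau)^2T$.

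Write $J=\{y_1,\dots,y_a\}$ and $W_j(\psi)=N_W(\{\psi(y_1),\dots,\psi(y_{j-1})\})$. By telescoping,
\begin{equation}\label{eq:tele}
\deg_W(\psi(J))-p^a|W|=\sum_{j=1}^ap^{a-j}\Big(\deg_{W_j(\psi)}(\psi(y_j))-p|W_j(\psi)|\Big).
\end{equation}
Fix $j$, and group the maps in $\cB$ by their restriction $\chi$ to $H-y_j$. The set $W_j(\psi)=W_j(\chi)$ depends only on $\chi$. Let $A_\chi$ be the set of images of $y_j$ in the group of $\chi$, so that $\sum_\chi|A_\chi|=|\cB|$. The sum over $\psi\in\cB$ of the $j$th bracket in~\eqref{eq:tele} has absolute value at most
\begin{equation}\label{eq:cs}
\sum_\chi\big|e(A_\chi,W_j(\chi))-p|A_\chi||W_j(\chi)|\big|\le\beta\sqrt{|\cB|}\Big(\sum_\chi|W_j(\chi)|\Big)^{1/2}.
\end{equation}
A vertex $w\in W$ lies in $W_j(\chi)$ exactly when $\chi$ maps $y_1,\dots,y_{j-1}$ into $N(w)$, a set of size at most $2pn$. Apply Lemma~\ref{lem:upper} to $H-y_j$, with $u_y=2pn$ for these $j-1$ vertices and $u_y=n$ for the others. Since $e(H-y_j)\ge e(H)-(k-1)$, we get
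\[\sum_\chi|W_j(\chi)|\le|W|(2p)^{e(H-y_j)+j-1}n^{v(H)-1}\le p^{j-k}T.\]
Summing~\eqref{eq:tele} over $\cB$ and using~\eqref{eq:cs} and $j\le k$ now gives
\[\tau p^an|\cB|\le\beta\sqrt{|\cB|T}\sum_{j=1}^ap^{a-(j+k)/2}\le k\beta p^{a-k}\sqrt{|\cB|T}\le k\eps p^an\sqrt{|\cB|T},\]
as required.
\end{proof}

\section{The random embedding}\label{sec:random}

This section proves Proposition~\ref{prop:random}. As in the work of Alon and F\"uredi~\cite{AF}, we embed in rounds, following a colouring of the square of $F$. Vertices with too few available images are postponed and placed in a reserve, as in~\cite{ABHKP16}. The number of rounds is bounded, so a suitable upper bound on the probability of each choice reduces the analysis to the counts of Section~\ref{sec:count}.

\subsection{Setting up}
Fix
\[t=3(k^2+1)(k+1),\qquad\alpha=\frac\gamma{5t},\qquad\sigma=\frac\alpha{2^{k+2}},\qquad\eta_0=\frac{\sigma^2}{2^{k+7}}.\]
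Given $\eta\le\eta_0$, let $M=4/\eta$, and let $\eps$ be sufficiently small in terms of all these constants. In particular, $n$ is large.

Colour $V(F)$ with $k^2+1$ colours so that vertices at distance one or two receive different colours. List first the colour classes restricted to $V(F)\setminus(X\cup B)$, then those restricted to $B$, and then those restricted to $X$. Let $N^-(x)$ be the set of neighbours of $x$ in earlier sets of this list. Finally, split each set into $k+1$ consecutive parts according to the value of $|N^-(x)|$. This gives a partition of $V(F)$ into possibly empty sets $I_1,\dots,I_t$ with the following properties, where $t_0=2t/3$.
\begin{itemize}
\item Each $I_i$ is independent, and no vertex has two neighbours in $I_i$.
\item Each $x\in I_i$ has $N^-(x)=N_F(x)\cap(I_1\cup\dots\cup I_{i-1})$, and $|N^-(x)|=a_i$ depends only on $i$.
\item We have $X=I_{t_0+1}\cup\dots\cup I_t$, and $J_x\subseteq N^-(x)$ for all $x\in X\cup B$.
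\end{itemize}
Put $d_i=p^{a_i}n\ge n^{1/3}$ and $\ell_i=\lceil\sigma d_i\rceil$.

Using~\eqref{eq:Vstar}, choose disjoint \emph{reserves} $Y_1,\dots,Y_t\subseteq V^*\setminus R$ of size $\lceil\alpha n\rceil$. Let $Y_0$ consist of all other vertices of $G-R$. Then $|Y_0|\ge n-\gamma n/2$. So at least $\gamma n/2$ vertices of $Y_0$ remain unused while we embed $F-X$.

\subsection{The algorithm}
For $i=1,\dots,t_0$, round $i$ either embeds $I_i$ or aborts. For an unembedded vertex $y\in I_j$ with $b$ embedded neighbours, let $C(y)$ be the common neighbourhood in $Y_j$ of the images of those neighbours. We maintain
\begin{equation}\label{eq:inv}
(p/2)^b|Y_j|\le|C(y)|\le(2p)^b|Y_j|.
\end{equation}
At the start of round $i$, define for each $x\in I_i$ the list $L(x)$ of all $v\in N(\phi(N^-(x)))$ such that
\[p|C(y)|/2\le\deg_{C(y)}(v)\le2p|C(y)|\qquad\text{for every unembedded neighbour $y$ of $x$}.\]
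Each $y$ has at most one neighbour in $I_i$. So~\eqref{eq:inv} is preserved if every $x\in I_i$ is mapped into $L(x)$.

If $x$ has an unembedded neighbour $y$, then $a_i\le k-1$ and $|C(y)|\ge(p/2)^{k-1}\alpha n$. By Lemma~\ref{lem:deg}, the degree conditions exclude at most $k2^{k+2}\eps^2p^{k-1}n/\alpha\le\sigma d_i$ vertices. Together with~\eqref{eq:inv}, this shows that for every $x\in I_i$,
\begin{equation}\label{eq:lists}
|N(\phi(N^-(x)))\setminus L(x)|\le\sigma d_i,\qquad|C(x)|\le2^kd_i,\qquad|L(x)\cap Y_i|\ge3\sigma d_i.
\end{equation}
If all $t_0$ rounds are completed, we put $L(x)=N(\phi(N_F(x)))$ for $x\in X$. Then~\eqref{eq:lists} holds for $i>t_0$ too.

Round $i$ has two steps.
\begin{enumerate}[label=\emph{Step \arabic*.},leftmargin=*]
\item Go through the vertices $x\in I_i$ in a fixed order. If $L(x)\cap Y_0$ has at least $\sigma d_i$ unused vertices, map $x$ to one of them chosen uniformly at random. Otherwise postpone $x$.
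\item Let $S_i$ be the set of postponed vertices. Choose, by a fixed rule, sets $L'(x)\subseteq L(x)\cap Y_i$ of size $\ell_i$ for $x\in S_i$, such that no vertex lies in more than $\ell_i/8$ of them. If there are no such sets, abort. Otherwise go through the vertices $x\in S_i$ in a fixed order. If more than half of $L'(x)$ has been used, abort. If not, map $x$ to a uniformly random unused vertex of $L'(x)$.
\end{enumerate}
Let $\phi$ be the partial embedding at the time the algorithm stops. We say that $I_i$, and each of its vertices, is \emph{reached} if rounds $1,\dots,\min\{i-1,t_0\}$ are completed. For $x\in I_i$, the notation $C(x)$ from now on means $N_{Y_i}(\phi(N^-(x)))$.

The next lemma is a form of spreadness in the sense of~\cite{FKNP,PSSS}, adjusted to the density of $G$.

\begin{lem}\label{lem:spread}
For every $D\subseteq V(F)$ and every map $\psi:D\to V(G)$, the probability that $\phi$ is defined on $D$ and agrees there with $\psi$ is at most
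\[\prod_{y\in D}\frac2{\sigma p^{|N^-(y)|}n}.\]
\end{lem}

\begin{proof}
At each random choice, the vertex $y$ to be embedded is determined by the past, and its image is uniform among at least $m_y=\sigma p^{|N^-(y)|}n/2$ vertices. Hence the product of $m_y\mathbf 1[\phi(y)=\psi(y)]$ over the vertices $y\in D$ embedded so far is a nonnegative supermartingale starting at $1$. On the event in question, its final value is $\prod_{y\in D}m_y$.
\end{proof}

\subsection{Deviant vertices}
For $W\subseteq V^*$, call $x\in V(F)$ \emph{$W$-deviant} if $x$ is reached and some $J\subseteq N^-(x)$ satisfies
\[\big|\deg_W(\phi(J))-p^{|J|}|W|\big|>p^{|J|}n/M.\]

\begin{lem}\label{lem:tail}
Let $W\subseteq V^*$, and let $s>0$ satisfy $s\ge|W|/M$. With probability at least $1-e^{-Ms}$, there are fewer than $s$ $W$-deviant vertices.
\end{lem}

\begin{proof}
Let $D(x)$ be the smallest set which contains $N^-(x)$ and which contains $N^-(y)$ whenever it contains $y$. Its vertices lie in classes before that of $x$, and within distance $t$ of $x$. Also $|D(x)|\le k^t$, and $\phi$ is defined on $D(x)$ whenever $x$ is reached. Writing $H_x=F[D(x)]$, we have
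\begin{equation}\label{eq:closed}
\sum_{y\in D(x)}|N^-(y)|=e(H_x).
\end{equation}
Since $x\notin D(x)$, the vertices of $N^-(x)$ have degree at most $k-1$ in $H_x$. Apply Lemma~\ref{lem:atyp} with $\tau=1/M$ to each $J\subseteq N^-(x)$. It follows that if $x$ is $W$-deviant, then $\phi|_{D(x)}$ belongs to a fixed family of at most
\[c\,\eps^2\,\frac{|W|}n\,p^{e(H_x)}n^{v(H_x)}\]
maps, where $c$ depends only on $k$ and $M$.

Put $\kappa=c\,\eps^2(2/\sigma)^{k^t}$. Suppose that $D(x_1),\dots,D(x_m)$ are pairwise disjoint. By Lemma~\ref{lem:spread}, applied to their union, and by~\eqref{eq:closed}, the probability that $x_1,\dots,x_m$ are all $W$-deviant is at most $(\kappa|W|/n)^m$.

At most $K=k^{2t+1}$ vertices lie within distance $2t$ of a given vertex of $F$. So among any $s$ or more vertices there are $m=\lceil s/K\rceil$ whose sets $D(x)$ are pairwise disjoint. The probability of at least $s$ deviant vertices is therefore at most
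\[\binom nm\Big(\frac{\kappa|W|}n\Big)^m\le\Big(\frac{e\kappa|W|}m\Big)^m\le(e\kappa KM)^m\le e^{-KMm}\le e^{-Ms},\]
provided that $\eps$, and hence $\kappa$, is small enough.
\end{proof}

We now take a union bound over $W$. For large sets this is immediate. There are too many small sets for this, so we replace each of them by a member of a much smaller family, in the spirit of the method of Kleitman and Winston~\cite{KW}.

\begin{lem}\label{lem:good}
With high probability, both of the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{G:large} For every $W\subseteq V(G)$ with $|W|\ge\eta n$, at most $\eta n$ reached vertices $x$ have a set $J\subseteq N^-(x)$ with $\deg_W(\phi(J))<p^{|J|}|W|/2$.
\item\label{G:small} For every reached class $I_i$ and every $W\subseteq Y_i$ with $|W|\le16\eta n$, at most $|W|/16$ vertices $x\in I_i$ satisfy $|C(x)\cap W|\ge\sigma d_i$.
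\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:tail} with $s=\eta n$. With probability at least $1-2^ne^{-4n}$, every subset of $V^*$ has fewer than $\eta n$ deviant vertices. If $|W|\ge\eta n$ and a reached vertex $x$ is not $(W\cap V^*)$-deviant, then by~\eqref{eq:Vstar} each $J\subseteq N^-(x)$ satisfies
\[\deg_W(\phi(J))\ge p^{|J|}\big(|W|-8\eps^2n-n/M\big)\ge p^{|J|}|W|/2.\]
This proves~\ref{G:large}.

For~\ref{G:small}, fix $i$ and an integer $w$ with $\sigma d_i\le w\le16\eta n$. Let $\cW_{i,w}$ be the family of sets of size at most $2^{k+1}w/\sigma$ which are unions of at most $2w/(\sigma d_i)$ sets of the form $N_{Y_i}(T)$ with $|T|\le k$. This family does not depend on the random choices. Since $d_i\ge n^{1/3}$, we have
\[|\cW_{i,w}|\le(n^k+1)^{2w/(\sigma d_i)}\le e^w.\]
As $M\ge2^{k+5}/\sigma$, we may apply Lemma~\ref{lem:tail} to each $W'\in\cW_{i,w}$ with $s=w/16$. Moreover,
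\[t\sum_{w\ge\sigma n^{1/3}}e^{w-Mw/16}=o(1).\]
So with high probability, for all $i$ and $w$, each $W'\in\cW_{i,w}$ has fewer than $w/16$ deviant vertices.

Assume this, and suppose that~\ref{G:small} fails for $I_i$ and a set $W$ of size $w$. Let $S$ be the set of $x\in I_i$ with $|C(x)\cap W|\ge\sigma d_i$. Then $|S|>w/16$, and in particular $w\ge\sigma d_i$. Start with $W'=\emptyset$. While some $x\in S$ satisfies $|(C(x)\cap W)\setminus W'|\ge\sigma d_i/2$, add all of $C(x)$ to $W'$. This happens at most $2w/(\sigma d_i)$ times, so by~\eqref{eq:lists} the final set $W'$ lies in $\cW_{i,w}$. In particular,
\[|W'|\le2^{k+5}\eta n/\sigma\le\sigma n/4.\]
When the procedure stops, every $x\in S$ has $|C(x)\cap W'|>\sigma d_i/2$. Therefore
\[\deg_{W'}(\phi(N^-(x)))-p^{a_i}|W'|>\sigma d_i/4\ge d_i/M.\]
So every vertex of $S$ is $W'$-deviant, a contradiction.
\end{proof}

\subsection{Completing the proof}

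\begin{proof}[Proof of Proposition~\ref{prop:random}]
We first bound the probability of aborting because more than half of some $L'(x)$ has been used. Condition on the history up to the choice of the sets $L'(x)$ in round $i$, and fix $x\in S_i$. No vertex of $Y_i$ has been used at this point. Whatever happens before its turn, a vertex $x'\in S_i$ is mapped into $L'(x)$ with probability at most $2|L'(x)\cap L'(x')|/\ell_i$. These bounds sum to at most $\ell_i/4$, because each vertex lies in at most $\ell_i/8$ of the sets. By Lemma~\ref{lem:chernoff}, the probability that half of $L'(x)$ is ever used is at most $e^{-\ell_i/12}$. As $\ell_i\ge\sigma n^{1/3}$, a union bound shows that with high probability no abort of this kind occurs.

Fix an outcome with no such abort, in which the conclusions of Lemma~\ref{lem:good} also hold. We claim that:
\begin{itemize}
\item[$(*)$] if $I_i$ is reached and $S\subseteq I_i$ has size at most $\eta n$, then there are sets $L'(x)\subseteq L(x)\cap Y_i$ of size $\ell_i$, for $x\in S$, with no vertex in more than $\ell_i/8$ of them.
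\end{itemize}
Indeed, let $W\subseteq Y_i$ with $|W|\le16|S|$. If $|(L(x)\cap Y_i)\setminus W|<\ell_i$, then~\eqref{eq:lists} gives $|C(x)\cap W|\ge3\sigma d_i-\ell_i\ge\sigma d_i$. So $(*)$ follows from Lemma~\ref{lem:good}\ref{G:small} and Lemma~\ref{lem:thin}.

Suppose that round $i$ begins, and let $W$ be the unused part of $Y_0$ after Step~1. Then $|W|\ge\gamma n/2\ge\eta n$. Every postponed vertex $x$ has $|L(x)\cap W|<\sigma d_i$, so by~\eqref{eq:lists},
\[\deg_W(\phi(N^-(x)))<2\sigma d_i\le p^{a_i}|W|/2.\]
Hence $|S_i|\le\eta n$ by Lemma~\ref{lem:good}\ref{G:large}, and $(*)$ provides the sets needed in Step~2. Thus the algorithm never aborts, and $\phi$ is an embedding of $F-X$ in $G-R$.

Every vertex is now reached, so property~\ref{P:a} follows from Lemma~\ref{lem:good}\ref{G:large} with $J=J_x$. For~\ref{P:b}, apply $(*)$ to $S=X_0\cap I_i$ for each $i>t_0$. The sets $L'(x)$ have size $\ell_i$ and cover each vertex at most $\ell_i/8$ times, so they have distinct representatives by Hall's theorem. The reserves $Y_i$ with $i>t_0$ are disjoint and unused, and $X$ is independent. Hence these representatives extend $\phi$ to $X_0$.
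\end{proof}

\section{The final matching}\label{sec:match}

Removing a maximal set which fails to expand is a familiar way to obtain an expander, see for example~\cite{Mon}. We do this on both sides of $\cA$ at once. For a set $S$ of vertices of $\cA$, write $\partial S$ for the set of vertices with a neighbour in $S$.

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Among all $X_0\subseteq X$ and $Z\subseteq V$ with $|X_0|,|Z|\le m$ and
\begin{equation}\label{eq:clean}
|\partial X_0\cap(A\setminus Z)|\le|X_0|,\qquad|\partial Z\setminus X_0|\le|Z|,
\end{equation}
choose a pair maximising $|X_0|+|Z|$. The pair of empty sets shows that this is possible.

Suppose that $L$ is as in the lemma, but $\cA[X\setminus X_0,L]$ has no perfect matching. By Hall's theorem there are nonempty sets $S\subseteq X\setminus X_0$ and $T\subseteq L$ with no edge between them and with $|S|+|T|>|L|$. One of them has size at most $m$.

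Suppose that $|S|\le m$. Since $A\setminus Z\subseteq L$, we have $|\partial S\cap(A\setminus Z)|\le|L\setminus T|<|S|$. So the pair $(X_0\cup S,Z)$ satisfies~\eqref{eq:clean}, and maximality gives $m<|X_0\cup S|\le2m$. Then at most $3m$ vertices of $A$ have a neighbour in $X_0\cup S$. More than $m$ vertices of $A$ have none, contrary to the hypothesis.

Suppose that $|T|\le m$. Then $|\partial T\setminus X_0|\le|X\setminus X_0|-|S|<|T|$. So $(X_0,Z\cup T)$ satisfies~\eqref{eq:clean}, and $m<|Z\cup T|\le2m$. At most $3m$ vertices of $X$ have a neighbour in $Z\cup T$, which gives the same contradiction.
\end{proof}

\section{Constructions}\label{sec:constr}

We use the following result. The case $s=3$ is due to Alon~\cite{Alon} and the case $s=4$ to Han, Ihringer and Van Maldeghem~\cite[Theorem 1.1]{HIV}.

\begin{thm}\label{thm:free}
For $s\in\{3,4\}$ and infinitely many $N$, there is a $K_s$-free $(N,d,\lambda)$-graph with $d=\Theta(N^{1-1/(2s-3)})$ and $\lambda=O(\sqrt d)$.
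\end{thm}

Taking $p=d/N$, we obtain for arbitrarily small $p$ a $K_s$-free graph $\Gamma_s$ on $N$ vertices with
\begin{equation}\label{eq:gamma}
N=\Theta(p^{3-2s})\qquad\text{and}\qquad\|A(\Gamma_s)-p\mathbf J\|=O(p^{s-1}N).
\end{equation}
Here $A(\Gamma_s)$ is the adjacency matrix, $\mathbf J$ is the all-ones matrix and $\|\cdot\|$ is the operator norm. For $s=2$, the edgeless graph $\Gamma_2$ on $\lceil1/p\rceil$ vertices also satisfies~\eqref{eq:gamma}.

Both constructions have vertex set $\{v\}\cup S\cup U$, with $N(v)=S$, $|S|\le pn$ and $|U|\ge0.9n$. Say that a pair of these three parts, possibly equal, has \emph{discrepancy at most $\beta$} if~\eqref{eq:bij} holds for all subsets $A$ of the first and $B$ of the second. If every pair has discrepancy at most $\beta$, then the graph is $(p,9\beta)$-bijumbled. We need three bounds.
\begin{itemize}
\item Pairs involving $\{v\}$ have discrepancy at most $\sqrt{|S|+p^2n}\le\sqrt{2pn}$, by Cauchy--Schwarz.
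\item Suppose that two parts are mapped onto $V(\Gamma_s)$, with all fibres of size $b$ and $b'$ respectively, and that vertices are adjacent exactly when their images are. The corresponding block of the matrix $A(G)-p\mathbf J$ has norm $\sqrt{bb'}\,\|A(\Gamma_s)-p\mathbf J\|$. So the discrepancy is $O(p^{s-1}N\sqrt{bb'})$.
\item For $n^{-1/3}\le p\le1/2$, with high probability $G(n,p)$ is $(p,O(\sqrt{pn}))$-bijumbled (see~\cite[Section 2.2]{KS06}). By Chernoff's inequality, with high probability each of its vertices also has at least $pn/2$ neighbours in $U$. We let $G_0$ denote an outcome with both properties.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Take $p$ small and $\Gamma_k$ as in~\eqref{eq:gamma}. The bounds on $D$ imply that $p^{2k-1}n\ge4$ and $D\ge p^{2-2k}\ge N$. Let $b=\lceil D/N\rceil$, so that $D\le bN\le2D\le pn$.

Let $S$ have size $bN$, and let $G[S]$ be obtained from $\Gamma_k$ by replacing each vertex with an independent set of size $b$. Join $v$ to exactly the vertices of $S$. Use the edges of $G_0$ inside $U$ and between $S$ and $U$. Then $\delta(G)\ge D$, and every discrepancy is $O(p^{k-1}D+\sqrt{pn})=O(p^{k-1}D)$. As $G[S]$ is $K_k$-free, $v$ lies in no copy of $K_{k+1}$.
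\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:power}]
Take $p$ small and $\Gamma_{k+1}$ as in~\eqref{eq:gamma}. This graph is $pN$-regular. For any integer $b\ge1$, let $b'=\lceil b/p\rceil$, $|S|=bN$, $|U|=b'N$ and $n=1+|S|+|U|$. Then $pn/2\le|S|\le pn$ and $n=\Omega(p^{-2k})$.

Let $\pi:S\cup U\to V(\Gamma_{k+1})$ be $b$-to-one on $S$ and $b'$-to-one on $U$. Join $x\in S$ to $y\in S\cup U$ when $\pi(x)\pi(y)$ is an edge of $\Gamma_{k+1}$. Join $v$ to exactly the vertices of $S$, and use the edges of $G_0$ inside $U$. Then $\delta(G)\ge pn/2$, and every discrepancy is
\[O\big(p^k\sqrt{|S||U|}+\sqrt{pn}\big)=O(p^{k+1/2}n).\]
Suppose that $G$ contains the $k$th power of a Hamilton path. In one of the two directions along the path, $v$ is followed by vertices $u_1,\dots,u_{k+1}$. These form a clique, and $u_1,\dots,u_k\in N(v)=S$. Every edge of this clique meets $S$, so $\pi$ maps it to a copy of $K_{k+1}$ in $\Gamma_{k+1}$, a contradiction.
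\end{proof}

\section{Concluding remarks}

The main question left open is whether Theorem~\ref{thm:main} is tight for $k\ge5$. The proof of Proposition~\ref{prop:tight} works for any $k$ for which Theorem~\ref{thm:free} holds with $s=k$. So it would be enough to find optimally pseudorandom $K_k$-free graphs of the conjectured density. Graphs which are $K_{k+1}$-free, as suggested in~\cite{Mor}, are more than is needed. Our constructions are not regular, and we have not shown that the exponents in Propositions~\ref{prop:tight} and~\ref{prop:power} are forced for $(n,d,\lambda)$-graphs, beyond the cases covered by Theorem~\ref{thm:free} itself.

Proposition~\ref{prop:power} suggests that $\beta\le\eps p^{k+1/2}n$ is the right condition for the $k$th power of a Hamilton cycle when $\delta(G)=\Omega(pn)$. This is now known for $k=2$. For $k\ge3$, the condition obtained in~\cite{ABHKP17} is $\beta\le\eps p^{3k/2}n$. Our method does not improve on this, because the final matching uses common neighbourhoods of $2k$ vertices.

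\end{document}
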